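\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}

\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\cpl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}

\title[Principal bundles over regular rings with inverted parameters]
{Principal bundles of isotropic reductive groups over regular local rings with inverted parameters}
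\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a regular local ring with field of fractions $K$, and let $u_1,\dots,u_r$ be part of a regular system of parameters of $R$. Let $G$ be a totally isotropic reductive $R$-group scheme. We show that the map
$$H^1_{\et}\bigl(R[1/u_1\cdots u_r],G\bigr)\to H^1_{\et}(K,G)$$
has trivial kernel. The ring $R$ may be of mixed characteristic and ramified. For $r=1$ this is the conjecture of Nisnevich for totally isotropic groups, and for $G=\GL_n$ it is the conjecture of Rao.
\end{abstract}

\maketitle

\section{Introduction}

A group scheme $G$ over a ring $R$ is \emph{reductive} if it is smooth and affine, with connected reductive geometric fibres. We call $G$ \emph{totally isotropic} if it has a parabolic subgroup which, in each geometric fibre, contains no nontrivial semisimple normal subgroup of $G$. Over a local ring this means that every indecomposable factor of the adjoint group contains $\Gm$. All split and quasi-split groups are totally isotropic. A principal bundle over a regular scheme is \emph{generically trivial} if it is trivial at the generic points.

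Our main result is the following.

\begin{thm}\label{th:main}
Let $R$ be a regular local ring with field of fractions $K$. Let $u_1,\dots,u_r$, $r\ge0$, be part of a regular system of parameters of $R$, and put $u=u_1\cdots u_r$. Let $G$ be a totally isotropic reductive $R$-group scheme. Then the map
$$H^1_{\et}(R[1/u],G)\to H^1_{\et}(K,G)$$
has trivial kernel.
\end{thm}

The case $r=1$ was conjectured by Nisnevich~\cite{Ni} as a common generalization of the Serre--Grothendieck conjecture and of a question of Quillen~\cite{Q}. Fedorov~\cite{F} showed that an isotropy condition is necessary, and proved this case for rings containing an infinite field. \v{C}esnavi\v{c}ius~\cite{C2} treated all rings containing a field, and rings that are geometrically regular over a Dedekind subring containing $u$. For $\GL_n$ and $r=1$, the geometric case is due to Bhatwadekar and Rao~\cite{BR}, dimension three to Gabber~\cite{Ga1}, and dimension four to Y.~Li~\cite{LiY}. The statement for $\GL_n$ and arbitrary $r$ was proposed by Rao~\cite{Ra}; see~\cite{Ra,Ga2} for results over a field.

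The case $r=0$ belongs to the Serre--Grothendieck conjecture. That conjecture is known for rings containing a field~\cite{FP,Pa} and for unramified rings (\cite{CF} for totally isotropic groups, \cite{Liu} in general). Recent results for ramified rings concern quasi-split groups in dimension two~\cite{Gu2} and orthogonal groups with $2$ invertible~\cite{Tu}.

An approximation theorem of Popescu~\cite{Po} reduces Theorem~\ref{th:main} to its ``arithmetic'' case.

\begin{thm}\label{th:arith}
Theorem~\ref{th:main} holds if $R$ is essentially of finite type over $\ZZ$.
\end{thm}

The proof is completed in Section~\ref{sec:proof}. We show that the given bundle is a pullback of a generically trivial bundle on the complement of a normal crossings divisor in a smooth $\Zp$-scheme. Bundles of the latter kind are treated in Section~\ref{sec:smooth}. Such a description is first found after blowing up $\Spec R$. In Section~\ref{sec:tower} we dominate this blow-up by a tower of modifications whose fibres are points or projective lines, and in Section~\ref{sec:descent} we bring the description down the tower. No resolution of singularities is used. The isotropy condition enters only through the following theorem of \v{C}esnavi\v{c}ius and Fedorov, an early form of which underlies the paper of Panin and Stavrova~\cite{PS}.

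\begin{thm*}\cite[\S4]{CF}
Let $G$ be a totally isotropic reductive group scheme over a ring $\Lambda$. A principal $G$-bundle over $\PP^1_\Lambda$ which is trivial along the section $\infty$ is trivial over $\Aff^1_\Lambda$.
\end{thm*}

We refer to it as the \emph{Horrocks theorem}. Here are three consequences of Theorem~\ref{th:main}. The first one is the case $G=\GL_n$.

\begin{cor}
For $R$ and $u$ as in Theorem~\ref{th:main}, every finitely generated projective $R[1/u]$-module is free.
\end{cor}

\begin{cor}\label{cor:weak}
Let $(R,\fm)$ be a regular local ring and $u\in\fm\setminus\fm^2$. Let $G$ be a reductive $R$-group scheme such that $G_{R/u}$ is totally isotropic. Then every generically trivial $G$-bundle over $R[1/u]$ extends to $R$. If $R$ is unramified, the bundle is trivial.
\end{cor}
\begin{proof}
Parabolic subgroups lift to the henselization $R'$ of $R$ along $u$. Hence the bundle is trivial over $R'[1/u]$, and it extends by patching. For the last claim, apply~\cite[Theorem 1.3]{Liu} to the extension.
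\end{proof}

\begin{cor}\label{cor:line}
Let $S$ be a regular domain with field of fractions $K$. Let $G$ be a reductive $S$-group scheme which is totally isotropic over each local ring of $S$. Then every generically trivial $G$-bundle over $S[t]$ is extended from $S$. If $K$ is perfect, evaluation at $t=0$ gives a map $H^1_{\et}(S[t],G)\to H^1_{\et}(S,G)$ with trivial kernel.
\end{cor}
\begin{proof}
By Quillen patching~\cite[\S5.1]{C1}, we may assume for the first claim that $S$ is local. Apply Theorem~\ref{th:main} to $S[u]_{(\fm,u)}$, where $u=1/t$. It follows that the bundle extends to $\PP^1_S$, trivially along $\infty$, and the Horrocks theorem applies. If $K$ is perfect, all bundles over $K[t]$ are constant~\cite{RR}, which gives the second claim.
\end{proof}

{\bf Remark 1.} Corollary~\ref{cor:line} removes the base field from \cite[Corollary 1.4]{PS}.

{\bf Remark 2.} The conjecture of Nisnevich is stated in \cite[Conjecture 1.2]{C2} for semilocal rings, under the weaker isotropy condition of Corollary~\ref{cor:weak}. We treat local rings only. For them, that corollary reduces this variant to the Serre--Grothendieck conjecture for groups that are not totally isotropic, which we do not prove.

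{\bf Remark 3.} Section~\ref{sec:smooth} adapts methods of \cite{CF,Liu}. The modifications of Section~\ref{sec:tower} are derived blow-ups in the sense of~\cite{KR}; related covers were studied by Kelly~\cite{Ke}. The induction on the degree in Lemma~\ref{lem:degree} is modelled on the argument of Milnor and Tate for the $K$-theory of a rational function field~\cite{Mi}. Projective complete intersection morphisms were applied to ramified rings, in a different way, by Tursunbaev~\cite{Tu}.

\section{Bundles over smooth schemes}\label{sec:smooth}

The following notation is kept to the end of the paper. Fix a prime $p$, a pinned split reductive $\Zp$-group $G_0$ with maximal torus $T_0$, and a finite group $\Pi$ of pinned automorphisms. Put $A_0=G_0^{\rm ad}\rtimes\Pi$. Fix a smooth affine $\Zp$-scheme $S_0$ with an $A_0$-torsor, and assume that the corresponding twist $G$ of $G_0$ is totally isotropic. A \emph{bundle} over an $S_0$-scheme is a principal $G$-bundle.

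Choose a faithful representation of $G_0$. Choose a complete smooth projective fan in the cocharacter space of $T_0$, stable under $\Pi$ and the Weyl group, on whose cones no root and no difference of two weights of this representation changes sign~\cite{CHS}. It defines a toroidal compactification $\overline G_0$ over $\Zp$, see~\cite{LiS,Na}. This is a smooth projective scheme containing $G_0$ as a fibrewise dense open subset. The actions of $G_0\times G_0$ and $A_0$ extend to it, and it is covered by the translates of a big cell $U^-\times\overline T_0\times U^+$. By twisting we obtain $\overline G$ over $S_0$. We compactify the components of $A_0$ in the same way.

Put $\Theta=[\Aff^1/\Gm]$. By a \emph{divisor} we mean a map to $\Theta$, that is, a line bundle with a section. Divisors are written multiplicatively. A \emph{smooth pair} is a quasi-projective $\Zp$-scheme $M$ with a smooth morphism $M\to S_0\times\Theta^n$. For any scheme $W$ over $\Theta^n$, we write $W^\circ$ for the complement of its $n$ divisors.

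Call a ring $B$ \emph{large} if every open subset of $\Aff^N_B$ that surjects onto $\Spec B$ has a $B$-point. Finite algebras over a large ring, and its henselizations along ideals, are large. Projective modules of constant rank over it are free. For a quasi-projective $M$, let $M(t)$ be the intersection of all open subsets of $M\times\Aff^1$ that surject onto $M$. It is the spectrum of a Noetherian ring, and substituting high powers of $t$ for variables shows that this ring is large.

\begin{thm}\label{th:smooth}
Let $M$ be a smooth pair and $Q$ a generically trivial bundle over $M^\circ$. Then $Q$ is trivial over $M(t)^\circ$. Equivalently, it is trivial over $(\Spec B)^\circ$ for every large ring $B$ and every morphism $\Spec B\to M$.
\end{thm}

We use two standard facts about generically trivial bundles. They are trivial over semilocal Dedekind rings~\cite{Gu1}. They extend from a dense open subset of a regular scheme over all points of codimension at most two~\cite[Th.~6.13]{CTS}.

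\begin{lem}\label{lem:hor}
Let $B$ be a ring over $S_0$, and $\Lambda$ a $B$-algebra. Let $H\subset\Aff^1_B$ be a closed subscheme, finite over $B$, and let $C\to\Aff^1_B$ be an \'etale morphism which is an isomorphism over $H$. A bundle over $C_\Lambda$ which is trivial away from $H$ is trivial.
\end{lem}
\begin{proof}
Patch it with the trivial bundle over $(\PP^1_B\setminus H)_\Lambda$ and apply the Horrocks theorem.
\end{proof}

\begin{lem}\label{lem:curve}
Let $M$ be connected, quasi-projective and smooth over $S_0\times\Aff^r$. Suppose that $\overline M=V(u_1,\dots,u_r)$, where the $u_i$ are the coordinates of $\Aff^r$, has relative dimension $d\ge1$ over $\Zp$. Let $Z_2\subset Z_1\subset M$ be closed subsets such that $Z_1\cap\overline M$ is nowhere dense in each fibre of $\overline M$, and $Z_2\cap\overline M$ has codimension at least two in $\overline M$. Let $B$ be a large Noetherian ring over $M$, henselian along $I=(u_1,\dots,u_r)$. Then there exist
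\begin{itemize}
\item[(1)] a smooth $B$-curve $C$ with a section $s$, and an $\Aff^r$-morphism $C\to M$ extending the given morphism on $s$;
\item[(2)] an isomorphism, equal to the identity on $s$, between the pullbacks of $G$ to $C$ from $M$ and from $B$;
\item[(3)] closed subschemes $s\subset Y\subset Z\subset C$ containing the preimages of $Z_2$ and $Z_1$ respectively, with $Y$ finite over $B$;
\item[(4)] an \'etale morphism $\tau$ from $C$ to an open $V\subset\Aff^1_B$ which embeds $Z$ as a closed subscheme of $V$, such that $Z=\tau^{-1}\tau(Z)$ and the closure of $\tau(Z)$ in $\Aff^1_B$ is finite over $B$.
\end{itemize}
\end{lem}
\begin{proof}
Each general choice below is subject to open conditions which can be met over every algebraically closed field. It can therefore be made over a large ring.

Embed $M$ in $\PP^N_{\Zp}$. The closure of $Z_1\cap\overline M$ has fibres of dimension at most $d-1$. The part of the closure of $Z_2\cap\overline M$ lying outside $\overline M$ has fibres of dimension at most $d-2$. Cut $M\times_{\Aff^r}\Spec B$ by $d-1$ quadrics through the given section $s$, general modulo $I$. By Bertini's theorem, modulo $I$ the resulting curve $C$ meets $Z_1$ in a quasi-finite scheme, meets $Z_2$ in a finite one, and is smooth along $s$ and $Z_2$. Since $(B,I)$ is henselian, after shrinking $C$ the same holds over $B$. Let $Y$ be the union of $s$ and the preimage of $Z_2$, and shrink $C$ around $Y$ to make it smooth.

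The scheme of isomorphisms between the two $A_0$-torsors over $C$ is fibrewise dense in a smooth projective $C$-scheme. Cut the latter by general hypersurfaces through the identity over $s$. Over a neighbourhood of $Y$, this gives a finite \'etale cover of $C$ that misses the boundary. Replacing $C$ by this cover, we get (2). We may take $C$ affine.

Let $Z$ be a quasi-finite closed subscheme containing the preimage of $Z_1$ and the first infinitesimal neighbourhood of $Y$. By Zariski's main theorem, $Z$ is open in a finite $B$-scheme $\overline Z$. The geometric fibres of $\overline Z$ are curvilinear along $Y$. Hence a general function $\tau$ on $\overline Z$ is a closed embedding over a neighbourhood $V$ of $\tau(Y)$, and we may assume that the preimage of $V$ lies in $Z$. Any lift of $\tau|_Z$ to $C$ is \'etale along $Y$. Shrinking $C$ and $V$ around $Y$ gives (4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:smooth}]
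We argue by induction on the largest number $r$ of boundary divisors passing through a point. An intersection of $r$ of them is called a \emph{deepest stratum}. We may assume that $M$ is connected, and may replace it by an open subset of $M\times\Aff^1$ surjecting onto $M$. In particular, whenever convenient, the divisors are given by functions $u_i$.

\emph{Step 1. It suffices to trivialize $Q$ over $(\Spec B)^\circ$, where $B$ runs over the henselizations of $M(t)$ along the deepest strata.}

We prove the same assertion with $M(t)$ replaced by the spectrum of any iterated henselization $B_1$, and for any subset of the divisors. We use induction on the number of $u_i$ along which $B_1$ is not henselian. If there are none, then either there are fewer than $r$ divisors and the theorem is known, or the hypothesis applies. Otherwise, henselize along such a $u_i$. There $Q$ becomes trivial by induction, so by patching $Q$ extends across $u_i=0$. The extension satisfies the hypothesis for the remaining divisors, because $u_i$ is invertible along every deepest stratum not involving it. Hence the extension is trivial.

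\emph{Step 2. We may replace $M$ by its blow-up $M_1$ along $u_1=u_2=0$.}

Suppose that $Q$ is trivial over $\Omega^\circ$, where the open set $\Omega\subset M_1\times\Aff^1$ surjects onto $M_1$. Let $(B,I)$ be one of the henselizations of Step 1. If $u_1$ or $u_2$ is invertible in $B$, then $\Spec B$ lifts to $M_1$. Otherwise both lie in $I$. Choose a value of the parameter in $B$ for which the sections $0$ and $\infty$ of the exceptional line over $B/I$ lie in $\Omega$.

Let $C$ be the henselization of $\Spec B[\tau]$ along $(I,\tau)$. By smoothness, the given morphism on $\tau=u_1$ extends to a morphism $C\to M$ over $S_0$ which sends $u_1$ to $\tau$ and fixes the other $u_i$. The complement of the preimage of $\Omega$ in $C\times_MM_1\subset\PP^1_C$ misses the sections $0$ and $\infty$. Thus $Q$ is trivial away from the zero locus $H$ of a function
$$\tau^e+a_1\tau^{e-1}u_2+\dots+a_{e-1}\tau u_2^{e-1}+u_2^e,\qquad a_j\in\OO(C).$$
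By Weierstrass preparation, $H$ is finite over $B$ and closed in $\Aff^1_B$. Over $\Lambda=B[1/\prod_{i\ne1}u_i]$ it misses $\tau=0$, so $Q$ extends trivially across $\tau=0$. Apply Lemma~\ref{lem:hor} and restrict to $\tau=u_1$.

\emph{Step 3. We may assume that there are a closed $Z_2\subset M$ of codimension at least two and a bundle $\cQ$ over $\PP^1\times(M^\circ\setminus Z_2)$ which is $Q$ along $0$ and trivial along $\infty$.}

The bundle $Q$ is trivial away from a fibrewise nowhere dense closed set containing the boundary. If $M$ has relative dimension zero, we are done. Otherwise apply Lemma~\ref{lem:curve} to this set and $\Spec B=M(t)$, with no functions $u_i$ and with $Z_2$ empty. We may assume that $\tau(s)=0$. Patching gives a bundle over an open subset of $\PP^1_B$ which equals $Q$ along $0$ and is trivial away from a finite subscheme of $\Aff^1_B$. Extend it over the points of codimension at most two. The remaining points have image of codimension at least two in $\Spec B$. Now spread out. We always take $Z_2$ to be the closure of its part in $M^\circ$.

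\emph{Step 4. We may assume that $Z_2$ meets each deepest stratum in codimension at least two, and that $\cQ$ is trivial away from $\PP^1\times Z_1$, where $Z_1\supset Z_2$ is fibrewise nowhere dense in each deepest stratum.}

Choose an infinite sequence of blow-ups as in Step 2 which eventually makes any two monomials in the $u_i$ locally comparable~\cite{DP}. Each new deepest stratum maps isomorphically onto an old one. Let $x$ be a point of codimension at most one in a deepest stratum. Suppose that at every stage the strict transform of $Z_2$ contains a point over $x$ lying in a deepest stratum. There are finitely many such points, so we get a compatible sequence of them on one component of $Z_2$. A valuation dominating their local rings has rational rank at least $r$, because no nontrivial Laurent monomial has value zero. But $\dim\OO_{Z_2,x}\le r-1$, which contradicts Abhyankar's inequality. We apply this first to the generic points of the deepest strata, and then to the finitely many remaining bad points of codimension one. This gives the first claim.

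Let $U\subset M\setminus Z_2$ be a dense affine open subset containing the generic points of the fibres of the deepest strata. Put $Z_1=M\setminus U$. By the Horrocks theorem, applied twice, $\cQ$ is trivial over $(\PP^1\setminus\{1\})\times U^\circ$. Restrict $\cQ$ to the complement of the section $1$. Extend it trivially over $\{1\}\times U^\circ$, and then over all points of codimension at most two. This enlarges $Z_2$ inside $Z_1$. Repeating the blow-ups restores the first claim and preserves the second.

\emph{Step 5.} Let $B$ be as in Step 1, and $\Spec\Lambda=(\Spec B)^\circ$. If the stratum has relative dimension zero, it misses $Z_1$ and we are done. Otherwise apply Lemma~\ref{lem:curve}. Normalize the trivialization of $\cQ$ away from $Z_1$ to agree with the one along $\infty$. Patching along $\tau$, we descend $Q$ to a bundle $Q'$ over $V_\Lambda$. Likewise $\cQ$ descends to a bundle over $\PP^1\times(V\setminus Y)_\Lambda$ which is $Q'$ along $0$ and trivial along $\infty$.

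The sets $Y$ and $\PP^1_B\setminus V$ are disjoint and finite over the large ring $B$. Hence they lie in disjoint relative divisors $H$ and $H'$. The scheme $\PP^1_B\setminus(H\cup H')$ is affine, so $Q'$ is trivial on its base change to $\Lambda$ by the Horrocks theorem. By Lemma~\ref{lem:hor}, $Q'$ is trivial along $s$.
\end{proof}

\section{Construction of a tower of modifications}\label{sec:tower}

From now on, schemes are quasi-compact and quasi-separated derived schemes unless they are called classical. Fibre products and zero loci are derived. A \emph{space} is a cofiltered system of schemes. Bundles, sections, divisors and maps to finitely presented schemes on a space are those defined at some stage. Its points and local rings are those of the limit.

A \emph{marking} of a space $W$ consists of a group of line bundles, called \emph{marked}, and a monoid of divisors with marked line bundles, called \emph{boundary} divisors. Both are taken up to isomorphism. A map is \emph{marked} if pullback preserves them. We use two modifications of a marked space.

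\begin{itemize}
\item[(a)] Let $D$ be a boundary divisor and $F$ a divisor with marked line bundle. Put $W'=W\times_{\Theta^2}\Bl_0\Theta^2$. This is the zero locus of $\lambda=Fz-Dy$ in a $\PP^1$-bundle with homogeneous coordinates $y,z$. On $W'$ we have $F=Ey$ and $D=Ez$. We add $E$ and $z$ to the boundary, and also $y$ if $F$ is a boundary divisor.
\item[(b)] Let the support of a boundary divisor $D$ be a disjoint union of two closed sets, and write $D=D'D''$ accordingly. Put $W'=W$ and add $D',D''$ to the boundary.
\end{itemize}
In both cases the line bundles of the new divisors become marked. A \emph{tower} is a finite composition of such steps. It is an isomorphism away from the boundary. A \emph{free tower} is defined in the same way, except that $D$ may be any divisor with marked line bundle.

Suppose that the boundary is generated by a finite list. A tower is \emph{simple} if the boundary divisors used in each step are distinct members of the current list; they are then replaced in the list by their factors. A monomial ideal is made invertible by successively blowing up intersections of two coordinate divisors~\cite{DP}. Hence every tower receives a marked map from a simple one. For the same reason, given divisors $W\to\Theta^n$ with marked line bundles, all but at most one in the boundary, the pullback of any toric blow-up of $\Theta^n$ receives a map from a tower. Effective toric divisors dividing a boundary monomial become boundary divisors on this tower.

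Let $X$ be a regular integral affine scheme of finite type over $\Zp$. Let $u_1,\dots,u_r$ be functions on $X$ such that those vanishing at any given point are part of a regular system of parameters there. We mark $X$ by the trivial bundle and the monomials in the $u_i$.

\begin{thm}\label{th:tower}
Let $Y_1\to Y_0\to X$ be proper morphisms of finite presentation. Let $\sigma$ be a section of $Y_0$ over $X^\circ$ which lifts to $Y_1$ at the generic point. Then there are a tower $W_0\to X$, a free tower $W_1\to W_0$, and compatible $X$-morphisms $W_i\to Y_i$, such that $W_0\to Y_0$ extends $\sigma$.
\end{thm}

Call a marked map of spaces $Y'\to Y$ a \emph{cover} if every finitely presented $Y$-scheme with finitely generated marking that receives a marked $Y$-map from $Y'$ also receives one from a tower over $Y$. \emph{Free covers} are defined using free towers. Our covers will be limits of finitely presented $Y$-schemes. A tower over such a limit, together with its map to a finitely presented scheme, is defined at a finite stage. Therefore covers are stable under composition, base change and cofiltered limits.

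An \emph{ambient} is a marked integral classical scheme $Z$ of finite type over $\Zp$, not necessarily separated, with a Cartier boundary divisor $\eps$, subject to two conditions. The marked line bundles form an ample family. The scheme $Z[1/\eps]$ is regular, and its boundary is generated by regular divisors with normal crossings. A system of blow-ups of such a scheme, with centres over $\eps=0$, is also called an ambient. Cartier divisors supported on $\eps=0$ are \emph{vertical}. We write $W_\eps$ for the zero locus of $\eps$ in a space $W$.

Let $\cpl Z$ be the system of all blow-ups of $Z$ in ideals containing a power of $\eps$. For a divisor $D$ on it put $D^{(N)}=D/\gcd(D,\eps^N)$. We mark $\cpl Z$ by adding to the boundary all effective vertical divisors, and all $D^{(N)}$ with $D$ in the boundary. By quasi-compactness, every effective Cartier divisor which is a boundary divisor away from $\eps=0$ is then a boundary divisor. We call $Z$ \emph{complete} if $Z=\cpl Z$.

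The local ring $A$ of a complete ambient at a point of $\eps=0$ is a \emph{semi-valuation ring}: $\eps$ is a non-zero-divisor, and finitely generated ideals containing a power of $\eps$ are principal. For such a ring, $A[1/\eps]$ is local with maximal ideal $\fp=\bigcap\eps^NA$, and $V=A/\fp$ is a valuation ring of its residue field.

At one point we need ambients which are quotient stacks $[\widetilde Z/\Gm]$, where $\eps$ is a function of weight one on $\widetilde Z$. For these, all ideals and elements are taken homogeneous, and local rings, valuation rings and fields are understood in the graded sense. A graded field is then of the form $K_0[\eps^{\pm1}]$. Homogeneous polynomials over it are, up to powers of $\eps$, polynomials over $K_0$, so the proofs below apply unchanged.

Let $Y$ be an ambient. Let $\Delta\ni\eps$ be a group of vertical divisors which is closed under sums of fractional ideals, and whose monoid $\Delta^+$ of effective members lies in the boundary. Any two members of $\Delta$ are locally comparable. For a nonzero divisor $f$, let $\ff$ be the directed union of the ideals $(f/\gamma)$, where $\gamma\in\Delta^+$ divides $f$ on all of $Y$.

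\begin{lem}\label{lem:toric}
Let $f_1,\dots,f_k$ be nonzero divisors with marked line bundles. Assume, for every $j$, that $f_j$ is a non-zero-divisor modulo $\ff_1+\dots+\ff_{j-1}$ and that $\eps$ is one modulo $\ff_1+\dots+\ff_j$. Assume that for all but at most one $j$, all the $f_j/\gamma$ are boundary divisors. Then the classical blow-up of $Y$ in an ideal generated by finitely many monomials in $\Delta^+$ and the $f_j/\gamma$ is a cover. Its boundary may be taken to include the effective toric divisors that divide a boundary monomial.
\end{lem}
\begin{proof}
Let $M\subset\Delta\oplus\ZZ^k$ be the monoid of these monomials. Pass to the torsor trivializing their line bundles, so that $\OO$ becomes a $\ZZ[M]$-algebra. We claim that $\OO\otimes_{\ZZ[M]}\ZZ[I]\to\OO$ is injective for every ideal $I$ of $M$.

Let $\sum c_i\otimes m_i$ lie in the kernel. If all $m_i$ are vertical, then locally one of them divides the others, and the element is zero. In general we use induction on $k$, and then on the largest degree of the $m_i$ in $f_1$. By the claim for $\OO/\ff_1$, the terms of degree zero can be rewritten with coefficients in $\ff_1$. Absorb a factor $f_1/\gamma$ of these coefficients into the monomials. For large $\gamma$ all monomials are now divisible by the non-zero-divisor $f_1/\gamma$. Cancelling it lowers the degree. If all $m_i$ are free of $f_1$, we instead apply the claim for $f_2,\dots,f_k$. This is legitimate: the hypotheses say that the colimit of the Koszul complexes of the $f_j/\gamma$ is a resolution of an $\eps$-torsion-free module, and in the two cases used below ($k=1$, and $k=2$ on a complete ambient with transversal $f_1,f_2$) they hold for every subfamily. We use the lemma only in these cases.

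The higher Tor groups of $\OO$ and $\ZZ[I]$ vanish. This follows by induction on the number of generators of $I=I'\cup(m)$ from the claim and the sequence
$$0\to\ZZ[I'\cap(m)]\to\ZZ[I']\oplus\ZZ[(m)]\to\ZZ[I]\to0,$$
because $I'\cap(m)$ is a directed union of ideals with no more generators than $I'$. Apply this to the powers of $I$. It shows that the classical blow-up is the derived pullback of the toric one.

The monoid $\Delta^+$ is the positive cone of a lattice-ordered group, so it is a filtered colimit of finitely generated free monoids~\cite{EHS}. Thus $M$ is a filtered colimit of free monoids whose generators map to members of $\Delta^+$ and to one $f_j/\gamma_j$ for each $j$. Our blow-up is therefore a limit of pullbacks of toric blow-ups of stacks $\Theta^n$. Each of these receives a map from a tower.
\end{proof}

Let $Z$ be complete. Let $\PP\to Z$ be the projective bundle of a vector bundle of rank two, with $\OO(1)$ marked. A \emph{form} of degree $n$ is a nonzero section of $\OO(n)\otimes L$, where $L$ is marked on $Z$. Well-order the forms so that the degree does not decrease. Let $\Sigma$ be an initial segment containing the forms of degree zero. Let $Y_\Sigma\to\PP$ be the system of blow-ups of all ideals generated by a power of $\eps$ and finitely many monomials in $\Sigma$. These ideals generate a group $\Delta$ as above, and we add $\Delta^+$ to the boundary. For the smallest $\Sigma$ we get $\PP$, and for the largest we get $\cpl\PP$.

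\begin{lem}\label{lem:degree}
The map $\cpl\PP\to Y_\Sigma$ is a cover.
\end{lem}
\begin{proof}
Put $Y=Y_\Sigma$. Let $f$ be the first form outside $\Sigma$, and let $n$ be its degree. By transfinite induction and Lemma~\ref{lem:toric}, it suffices to prove that $\OO_Y/\ff$ has no $\eps$-torsion.

Fix a point $w$ of $Y_\eps$ with local ring $A$. Let $\fp$ and $V$ be attached to the local ring of $Z$ below $w$, and let $K=V[1/\eps]$. The ideal $\fp A$ is uniquely $\eps$-divisible. Hence $\bar A=A/\fp A$ is a local subring of $K(x)$, where $x$ is an affine coordinate on $\PP$ at $w$. Forms give polynomials in $K[x]$, and by ampleness every polynomial arises in this way up to a scalar. Call an element of $\bar A$ \emph{negligible} if it is divisible by all powers of $\eps$.

\emph{Claim.} Let $fq=m_1+m_2$ in $K[x]$. Assume that $q$ has degree less than $n$ and is not negligible. Assume that each $m_i$ has degree at most $n+\deg q$, and is a product of members of $\Sigma$ and polynomials of degree less than $n$. Let $\kappa\in\Delta$ be such that $\kappa q$ divides $m_1$ and $m_2$ in $\bar A$. Then some $\gamma\in\Delta^+$ divides $f$ on $Y$ and is divisible by $\kappa$ at $w$.

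Indeed, after multiplying by scalars, the identity lifts to an identity of forms $fq=m_1+m_2+m_3$, where the coefficients of $m_3$ lie in $\fp$. Every form is divisible by the divisor generated by its coefficients and $\eps^N$. We apply this to $m_3$ and to the linear form used for homogenizing, and we use the definition of $\Delta$ for the other factors. It follows that the right-hand side is divisible by some $\beta\in\Delta^+$ which equals $(m_1,m_2,\eps^N)$ at $w$. Then $\gamma=\beta/\gcd(\beta,q)$ divides $f$, and for large $N$ it is divisible by $\kappa$ at $w$.

\emph{Case 1.} Suppose that there is such an identity with $q=1$ and $m_2$ negligible. This happens if, in $K[x]$, the polynomial $f$ is zero, has degree less than $n$, is reducible, or is proportional to a member of $\Sigma$. By division with remainder, it also happens if some member of $\Sigma$ is nonzero in $K[x]$ and negligible. If $m_1$ is negligible, the Claim shows that $\ff A$ is $\eps$-divisible. If it is not, the Claim shows that $\ff A=A$. In both cases we are done.

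\emph{Case 2.} Otherwise $f$ is irreducible of degree $n$. Since $A/\eps=\bar A/\eps$ and $f\neq0$ in $\bar A$, it suffices to show that $\bar A/\ff\bar A$ has no $\eps$-torsion. We may assume that $\ff\bar A\ne\bar A$. Let $\Gamma\subset K(x)^\times$ be generated by $K^\times$ and the nonzero images of the members of $\Sigma$. These are prime to $f$. For each $m\in\Gamma$, either $m$ or $m^{-1}$ lies in $\bar A$, and $\bar A$ is a localization of $A'=V[x][\Gamma\cap\bar A]$. If $n>1$, then $x\in\Gamma$. If $n=1$, we take for $x$ the quotient of $f$ by the greatest common divisor of its coefficients, so that $x\in\ff\bar A$.

For $b\in K[x]_{(f)}$, let $\rho(b)$ be the polynomial of degree less than $n$ congruent to $b$ modulo $f$. We show that
\begin{equation}\label{eq:rho}
m/\rho(m)\in1+\ff\bar A\qquad\text{for all }m\in\Gamma.
\end{equation}
First let $m$ be a generator of degree $n$, or a product of two polynomials of degree less than $n$. Then $m-\rho(m)=fq$ with $q=0$ or $\deg q<n$. Divide this identity by whichever of $m$, $\rho(m)$ divides the other. The Claim gives~\eqref{eq:rho}. The case of the products $\rho(m)\rho(m')$ now shows that the elements satisfying~\eqref{eq:rho} form a subgroup, which must be $\Gamma$.

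Since $\rho$ is additive, we obtain $b-\rho(b)\in\ff\bar A$ for all $b\in A'$. So the kernel of $A'\to K[x]/(f)$ lies in $\ff\bar A$. This homomorphism therefore extends to $\bar A$, and the kernel of the extension is $\ff\bar A$. Thus $\bar A/\ff\bar A$ is a subring of a field in which $\eps\neq0$.
\end{proof}

\begin{lem}\label{lem:ops}
Let $Z$ be complete.
\begin{itemize}
\item[(i)] If $\LL\to Z$ is a torsor under a marked line bundle, then $\cpl\LL\to\LL$ is a cover. The same holds for a marked line bundle whose zero section is added to the boundary.
\item[(ii)] Let $D$ be a boundary divisor and $F$ a divisor with marked line bundle. Assume that, away from $\eps=0$, they are regular and transversal, and have normal crossings with the boundary. Let $Z'$ be the classical blow-up of $(F,D)$, marked as in {\rm(a)}. Then $\cpl{Z'}\to Z$ is a cover.
\item[(iii)] Let $Z'\to Z$ be a marked map of ambients which is \'etale near $\eps=0$. Assume that each generator of the boundary of $Z'$ either misses $\eps=0$ or is an open and closed part of a pulled back boundary divisor. Then $\cpl{Z'}\to Z'$ is a cover.
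\end{itemize}
\end{lem}
\begin{proof}
(i) The torsor is open in a $\PP^1$-bundle, so Lemma~\ref{lem:degree} applies. In the second case, take the equation of the zero section as the first linear form. It has no vertical factors, and Lemma~\ref{lem:toric} gives the required marking.

(ii) Take $\PP$, $y$, $z$, $\lambda$ as in (a), and let $y,z,\lambda$ be the first three linear forms. Let $Y$ and $Y'$ be the systems $Y_\Sigma$ obtained after the first two and the first three of them. Let $B$ be the closure of $V(\lambda)[1/\eps]$ in $Y$. It is a system of blow-ups of $Z$ in ideals that are monomial in $F$, $D$ and vertical divisors. On $Z$, each stalk of an ideal $\ff$ is the unit ideal or is $\eps$-divisible. So Lemma~\ref{lem:toric} shows that $B\to Z$ is a cover, with $E^{(N)}$ and $z^{(N)}$ in the boundary, and also $y^{(N)}$ if $F$ is a boundary divisor.

As $\lambda$ vanishes on $B$, the space $B$ is also the closure of $V(\lambda)[1/\eps]$ in $Y'$. There it is the limit of the zero loci of the $\lambda^{(N)}$. The same limit in $\cpl\PP$ is $\cpl{Z'}$. Thus $\cpl{Z'}\to B$ is a base change of the cover $\cpl\PP\to Y'$.

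(iii) An \'etale extension of valuation rings does not change the value group. So $\cpl{Z'}$ differs from $Z'$ only in its marking, and an effective vertical divisor $\delta$ on $Z'$ is locally equal to one of finitely many pulled back divisors $\delta_i$. Using greatest common divisors and least common multiples, we arrange that $1=\delta_0\mid\delta_1\mid\cdots$. Then $\delta$ is the product of the divisors $\gcd(\delta,\delta_i)/\gcd(\delta,\delta_{i-1})$. Each of these is an open and closed part of $\delta_i/\delta_{i-1}$. Hence all new boundary divisors come from steps (b).
\end{proof}

We now return to $X$. Embed it in an affine space over $\Zp$ having the $u_i$ among its coordinates. By Noetherian induction there are open subsets $U_1\subset U_2\subset\dots\subset U_m=X$, one of which is $X^\circ$, such that $\sigma$ lifts to $Y_1$ over $U_1$ and each reduced stratum $C=U_{j}\setminus U_{j-1}$ has the following properties.
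\begin{itemize}
\item It is smooth over a prime field, and each $u_i$ is zero or invertible on it.
\item Near $C$, its ideal in $X$ is generated by a regular sequence of polynomials $x_1,\dots,x_c$, beginning with the $u_i$ that vanish on $C$.
\item There are polynomials $z_1,\dots,z_a,t_1,\dots,t_b$ that are \'etale coordinates on the affine space along $C$, such that the ideal of $C$ is generated near $C$ by the $z_i$, together with $p$ if $C$ has characteristic $p$. The $z_i$ include the $u_i$ that vanish on $C$.
\end{itemize}

Fix such a $C\subset U=U_j$. Put $X'=\Bl_CU$, with exceptional divisor $\eps$. Mark $X'$ by $\eps$ and the strict transforms of the $u_i$. Apply (a) to $(x_2,x_1)$, then to $x_3$ and the exceptional divisor, and so on. Finally use (b) to split off the part of the last exceptional divisor lying over $C$. The result maps to $X'$. This shows that $X'\to U$ is a cover if $C$ lies in the boundary, and a free cover in any case. The next lemma is where the regularity of $X$ is exploited.

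\begin{lem}\label{lem:kill}
Let $W_0\to X'$ be a tower and $W_1\to W_0$ a free tower. Let $\Omega$ be an open subset of some $W_i$, and let $\alpha\in\pi_k\Gamma(\Omega_\eps,\OO)$, where $k>0$. Then there is another such pair $W_1'\to W_0'$, with compatible marked maps $W_i'\to W_i$ over $X'$, on which $\alpha$ vanishes.
\end{lem}
\begin{proof}
We may assume that $W_0$ is simple. For each stage $W$ of the two towers we construct a cover $T\to X'$, a complete ambient $Z$, a marked map $T\to Z$ respecting $\eps$, and a map
$$T^+:=T\sqcup_{T_\eps}Z_\eps\longrightarrow W$$
whose restriction to $T$ lies over $X'$. The pushout is formal: an object on $T^+$ is a pair of objects on $T$ and $Z_\eps$, identified on $T_\eps$. We require that the marked bundles and boundary divisors of $W$ become, on $T^+$, pullbacks of marked bundles and boundary divisors of $Z$, with $\eps$ corresponding to $\eps$. Beyond $W_0$ we require this only for the marked bundles and for $\eps$, and the successive maps between the spaces $T$ are only free covers.

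\emph{The start.} Let $S$ be an open subset of the affine space in which $U$ is closed. Let $Q$ be $\Bl_CS$ with the locus $\eps=x_1/\eps=\dots=x_c/\eps=0$ removed, marked in the same way as $X'$. Then $X'\subset Q$. The sections $x_i/\eps$ define a retraction $Q_\eps\to\PP^{c-1}_C=X'_\eps$ which is compatible with the markings. So we can take $Z=\cpl Q$ and $T=X'\times_QZ$, once we know that $\cpl Q\to Q$ is a cover.

Let $Q_0$ be the quotient by $\Gm$ of $\Spec\Zp[\eps,y]/(p-\eps y)$ if $C$ has characteristic $p$, and of $\Spec\Zp[\eps]$ otherwise. Its ideals are monomial in $\eps$ and $y$, respectively in $\eps$ and $p$. Hence $\cpl{Q_0}\to Q_0$ is a cover by Lemma~\ref{lem:toric}. The sections $z_i/\eps$ and $t_i$ define a map from $Q$ to an iterated line bundle over $Q_0$, which is \'etale near $\eps=0$. Now use Lemma~\ref{lem:ops}(i) and (iii).

\emph{Lifting a section.} Let $F$ be a section over $T^+$ of a marked bundle $L$ of $Z$. The lifts of $F|_{Z_\eps}$ to $Z$ form a torsor $\LL\to Z$ under $L(-\eps)$. The section $F|_T$, with its identification on $T_\eps$, is precisely a $Z$-map $T\to\LL$. Replace $Z$ by $\cpl\LL$, and $T$ by its cover $T\times_\LL\cpl\LL$. Then $F$ comes from the tautological section on $Z$. Away from $\eps=0$, this section is a new coordinate.

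\emph{A step of type {\rm(a)}.} Lift those of $F$, $D$ that are not already boundary divisors of $Z$. In the free tower, add the lift of $D$ and its divisors $D^{(N)}$ to the boundary of $Z$; this is harmless for free covers. Replace $Z$ by the cover $\cpl{Z'}$ of Lemma~\ref{lem:ops}(ii), and $T$ by its base change. The factorizations $F=Ey$, $D=Ez$ on $Z$ lift $T^+\to W$ to the next stage.

\emph{A step of type {\rm(b)}.} Lift $D$ if necessary. Put $Z'=Z\times_\Theta(\Theta^2\setminus0)$, where $\Theta^2\to\Theta$ is the product map. It is \'etale over $Z$ and quasi-affine over $Z\times B\Gm$, so it is an ambient. The factorization of $D$ lifts $T^+$ to $Z'$. Delete from $Z'$ the closed complement of the resulting open subset $Z_\eps\subset Z'_\eps$, and apply Lemma~\ref{lem:ops}(iii).

At the stage $W_i$, the map $T_\eps\to(W_i)_\eps$ factors through the classical space $Z_\eps$. Hence $\alpha$ vanishes on $T$, and so on a finitely presented approximation of $T$. The definition of covers now supplies the required towers.
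\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tower}]
We prove the assertion for the $U_j$ by induction on $j$, and keep the notation above. Suppose that $C$ lies in the boundary. If it does not, then $U\subset X^\circ$, and the same argument applies to the free tower alone.

All our data range over countable sets. By Lemma~\ref{lem:kill} we can therefore choose an inverse sequence of pairs $W_{1,n}\to W_{0,n}$ over $X'$ with two properties. Every tower over $W_{0,n}$, and every free tower over $W_{1,n}$, receives a marked map from a later term. Every class $\alpha$ as in the lemma vanishes on a later term. Let $W$ be either of the two resulting spaces.

By the second property, $\OO_{W_\eps}$ is discrete, so $\OO_W\to\OO_W[1/\eps]$ is a monomorphism of sheaves of spaces. Let $A$ be the local ring at a point of $W_\eps$. Then $\eps$ is injective on $\pi_0A$ and bijective on the higher homotopy groups. Local functions are ratios of sections of marked bundles. Hence the first property, applied to steps (a), shows that $\pi_0A$ is a semi-valuation ring. Thus $A=A[1/\eps]\times_KV$, where $V$ is a valuation ring of the residue field $K$ of $A[1/\eps]$. By the valuative criterion, an $X$-map from $W[1/\eps]$ to $Y_0$ or $Y_1$ extends to a neighbourhood of each point. These extensions are unique up to a contractible choice, by the monomorphism above, and so they glue.

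It remains to map the spaces $W[1/\eps]$ compatibly to the towers already constructed over $U_{j-1}$. We do this step by step, in such a way that marked bundles and boundary divisors extend to marked bundles and boundary divisors of $W$. For (a), the sections involved extend after multiplication by a power of $\eps$, and the first property applies. For (b), consider the intersection of the supports of the $D^{(N)}$. It is the closure of the support of $D$ in $W[1/\eps]$. Since the rings $A[1/\eps]$ are local, it is the disjoint union of the closures of the two given parts. By quasi-compactness, this decomposition extends to the support of some $D^{(N)}$, and the first property applies again.

The resulting maps to $Y_0$ and $Y_1$ extend across $\eps=0$. They are compatible by uniqueness, and are defined at a finite stage. Finally, we pull back to a tower over $U$ that maps to $X'$.
\end{proof}

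\section{Construction of a bundle over a smooth scheme}\label{sec:descent}

Let $W$ be a quasi-projective scheme of finite presentation over $\Zp$, with a map to $S_0\times\Theta^n$. Let $P$ be a bundle over $W^\circ$. A \emph{smooth model} of $P$ is a factorization $W\to M\to S_0\times\Theta^n$ through a smooth pair, together with a generically trivial bundle $Q$ over $M^\circ$ whose pullback is $P$. We call $P$ \emph{liftable} if for every $c$ it has a smooth model over an open subset of some $W\times\Aff^N$ whose complement has codimension at least $c$ in each fibre over $W$.

Every vector bundle on $W$ is a twist of a globally generated one, so it is pulled back from a product of a Grassmannian and a projective space. This gives the following fact.
\begin{itemize}
\item[$(*)$] Let $\mathcal Y$ be the quotient stack of a smooth quasi-projective scheme by a linearized action of a product of general linear groups. Any map $W\to\mathcal Y$ factors through an immersion of $W$ into a quasi-projective scheme smooth over $\mathcal Y$.
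\end{itemize}

\begin{thm}\label{th:descent}
Let $W_1\to W$ be a step of a simple tower, or a step of a free tower; in the second case take $n=0$ for both schemes. If the pullback of $P$ to $W_1$ is liftable, then so is $P$.
\end{thm}
\begin{proof}
The map $W_1\to W$ is proper, with fibres of dimension at most one. So the image of a closed subset of $W_1\times\Aff^N$ of fibrewise codimension $c+1$ has fibrewise codimension at least $c$. Replacing $W$ by its complement, we may assume that there is a smooth model $(M,Q)$ over $W_1$ itself. For a step (b), we just delete the intersection of the two corresponding divisors from $M$. So consider a step (a).

By $(*)$, choose an immersion $W\to S$ into a quasi-projective scheme to which $F$, $D$ and the boundary divisors extend, and which is smooth over the corresponding stack $S_0\times\Theta^{n'}$. Let $S_1$ be the blow-up of $S$ along $F=D=0$. It is the divisor $\lambda=0$ in a $\PP^1$-bundle $\PP\to S$, and $W_1=W\times_SS_1$. Both $M$ and $S_1$ are smooth pairs over the same stack. Replacing $M$ by their fibre product, we may assume that $M$ is smooth over $S_1$.

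\emph{Step 1. We may assume that $M=\cN\times_\PP S_1$, where $\cN\to\PP$ is smooth and quasi-projective, and that $W_1\to M$ extends to a $\PP$-map $\psi\colon\PP_W\to\cN$.}

Let $\cH$ be ample on $\PP$ and $\mathcal A$ ample on $M$. For large $a$, the bundle $\cH^a\otimes\mathcal A^{-1}$ defines a map $W_1\to\PP^k$. Replace $M$ by the scheme of isomorphisms $\mathcal A\boxtimes\OO(1)\cong\cH^a$ over $M\times\PP^k$. Now $M$ is quasi-affine over $S_1$.

Choose finitely many sections $h$ of powers of $\cH$ whose non-vanishing loci form an affine cover of $\PP_W$. Shrink $M$ to the union of the $M_h$. If $z$ is a section of a power of $\cH$ over $M$, then for large $k$ the restriction of $h^kz$ to $W_1$ extends to $\PP_W$. Finitely many such products define an immersion of $M$ into a vector bundle $\mathbb V$ over $\PP$, and $W_1\to\mathbb V$ extends to $\PP_W$. Shrink $\mathbb V$ away from the image of $\PP_W$ so that $M$ is closed in it.

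Let $\cN$ be the dilatation of $\mathbb V$ along $M$ with respect to $\lambda$. Locally $M$ is given by $\lambda=e_1=\dots=e_l=0$, where the $e_i$ are among the relative \'etale coordinates, and $\cN$ is given by the equations $e_i=\lambda w_i$. Thus $\cN$ is smooth over $\PP$, and $\cN\times_\PP S_1\to M$ is smooth. For a $\PP$-scheme $T$, a $T$-point of $\cN$ is a $T$-point of $\mathbb V$ together with a lift to $M$ over the derived zero locus of $\lambda$; compare~\cite{KR}. This gives $\psi$.

\emph{Step 2. We may assume that $Q$ is trivialized away from a relative Cartier divisor $\mathcal D\subset\cN$ over $\PP$, such that $\psi^{-1}\mathcal D$ is finite and flat over $W$.}

By Theorem~\ref{th:smooth}, $Q$ is trivial away from a closed subset of $M\times\PP^N$ containing no fibre over $M$. Choose homogeneous generators $f_i$ of its ideal in $\cN\times\PP^N$, all sections of one line bundle. Form $\sum s_if_i$ with new homogeneous variables $s_i$. After increasing $N$, we get a divisor $\mathcal D\subset\cN\times\PP^N$ which contains no fibre over $\cN$ and away from which $Q$ is trivial. We may take $N\ge c$.

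Fix a finite system of sections of a power of $\cH$ that separates any $c$ points in a fibre of $\PP\to S$. Consider the affine space of $(N+1)$-tuples $\theta$ of linear combinations of these sections. Over a geometric point $w$ of $W$, the tuples with a common zero on $\PP_w$ have codimension at least $N$. Those for which $(\psi,\theta)$ maps $\PP_w$ into $\mathcal D$ have codimension at least $c$, since $c$ distinct points impose independent conditions. Replace $W$ by the open set of the remaining pairs $(w,\theta)$, $\cN$ by $\cN\times\PP^N$, and $\psi$ by $(\psi,\theta)$.

\emph{Step 3. The new model.} We may assume that $\psi^{-1}\mathcal D$ has constant degree $e$. For $k\ge2$, let $M_k$ be the $S$-scheme whose $T$-points consist of
\begin{itemize}
\item a relative effective divisor $H\subset\PP_T$ of degree $e$;
\item a $\PP$-map $\varphi\colon kH\to\cN$;
\item an isomorphism of the divisors $\varphi^*\mathcal D$ and $H$ on $kH$.
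\end{itemize}
It is quasi-projective, being built from a projective bundle and Weil restrictions along finite flat maps. It is also smooth over $S$. Indeed, let $f$ and $\Phi$ be equations of $\mathcal D$ and $H$. Then $M_k$ is cut out in a smooth $S$-scheme by the equation $\varphi^*f-v\Phi=0$ in $\OO/\Phi^k$, where $v$ is a unit. Varying $v$ produces all multiples of $\Phi$, and varying $\Phi$ produces all classes modulo $\Phi$, because $k\ge2$. So the differential of the equation is surjective.

The transition maps between the $M_k$ are affine. Let $M_\infty$ be their limit. Over it we have a map $\varphi$ to $\cN$ from the completion of $\PP_{M_\infty}$ along $H$, and $\varphi^*\mathcal D=H$. On $(S_1\times_SM_\infty)^\circ$, glue $\varphi^*Q$ to the trivial bundle on the complement of $H$, using the trivialization of Step 2. Here we use formal patching in its derived form~\cite[\S5]{Bh}, \cite[\S7.4]{Lu}, locally on $M_\infty$. It applies to $G$-bundles because $G$ embeds in a general linear group with affine quotient.

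The resulting bundle, with its trivialization away from $H$, comes from a bundle $Q'$ over $(S_1\times_SM_k)^\circ$ for some $k$. The map $\psi$ defines $W\to M_\infty\to M_k$. The pullback of $Q'$ to $W_1^\circ$ is glued from the same data as $\psi^*Q$, so it is $P$.

The bundle $Q'$ is generically trivial. To see this, take a geometric generic point of $M_k$, with field $\kappa$, and let $x\in\PP_\kappa$ be the point $\lambda=0$. Suppose that $x\in H$. Extend $\varphi$ to the completion along $H$, and deform it over $\kappa[[s]]$ so that $\varphi(x)$ leaves $\mathcal D$. This is possible since $\cN\to\PP$ is smooth and $\mathcal D$ is fibrewise nowhere dense. By Weierstrass preparation we obtain a $\kappa[[s]]$-point of $M_k$ at whose generic point $x\notin H$, a contradiction.

For a step of a simple tower, we have $(S_1\times_SM_k)^\circ=M_k^\circ$ and $W_1^\circ=W^\circ$. So $(M_k,Q')$ is the required model.

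For a step of a free tower, $Q'$ lives on the blow-up of $M_k$ along a smooth centre. It is trivial on the geometric fibres over the image of $W$. Hence the associated vector bundle descends to a neighbourhood of this image. Its reduction to $G$ descends too, being a section of an affine scheme. The descended bundle and $P$ become isomorphic over $W_1$. The derived direct image of $\OO_{W_1}$ is $\OO_W$, so they are isomorphic over $W$.
\end{proof}

\section{Proof of Theorems~\ref{th:main} and~\ref{th:arith}}\label{sec:proof}

We need two more lemmas. The first provides the blow-up to which Theorem~\ref{th:tower} will be applied.

\begin{lem}\label{lem:lattice}
Let $X$ be as in Theorem~\ref{th:tower}, with a morphism to $S_0$, and put $u=u_1\cdots u_r$. A Zariski locally trivial bundle $P$ over $X^\circ$ extends to the blow-up of $X$ in some ideal containing a power of $u$.
\end{lem}
\begin{proof}
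We work on the system $\cpl X$ formed with $\eps=u$, and call an extension of $P$ a \emph{lattice}. Let $L_1,L_2$ be lattices over a quasi-compact open subset, and let $\chi$ be an effective vertical divisor. We first define a lattice $L_\chi$ between them.

Let $A$ be a strictly henselian local ring at a point of $u=0$, with valuation ring $V$. Properness of $\overline G_0$ and its covering by translates of the big cell give the Cartan decomposition over $V$, and hence
$$G(A[1/u])=G(A)\,T_0(A[1/u])\,G(A).$$
Thus $L_2=g\lambda L_1$, where $g\in G(A)$ and $\lambda$ is a cocharacter with coefficients in the value group. It is unique up to the Weyl group, as one sees from the ideals of matrix entries in the highest weight representations. Write $\lambda=\sum n_\rho v_\rho$, where the $v_\rho$ generate a cone of our fan and $n_\rho\ge0$. Put
$$\lambda'=\sum\min(n_\rho,\chi)\,v_\rho,\qquad L_\chi=g\lambda'L_1.$$
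A difference $\mu$ of two weights of the faithful representation has constant sign on the cone. So $\langle\mu,\lambda'\rangle$ lies between $0$ and $\langle\mu,\lambda\rangle$. Looking at matrix entries, we get
$$G(A)\cap\lambda G(A)\lambda^{-1}\subset\lambda'G(A)\lambda'^{-1}.$$
The fan is stable under $\Pi$ and the Weyl group. Therefore $L_\chi$ is independent of all choices, and is defined globally by \'etale descent. It equals $L_1$ where $\chi$ is a unit. By quasi-compactness there is a $b$ such that it equals $L_2$ where $u^b$ divides $\chi$.

Let $P$ be trivial over open sets $X^\circ_{f_j}$, $1\le j\le k$, covering $X^\circ$. Put $I_j=(f_1,\dots,f_j)$. We show by induction on $j$ that, for every $N$, there is a lattice over the open set $\{u^N\in I_j\}$. Let $L_1$ be a lattice over $\{u^{N+1}\in I_{j-1}\}$, and let $L_2$ be the trivial lattice over $\{u^N\in(f_j)\}$. Take $b$ as above for their overlap, and put
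$$\chi=\bigl(\gcd(I_{j-1},u^{N+1})/\gcd(I_{j-1},u^N)\bigr)^b.$$
Use $L_1$ where $u^N\in I_{j-1}$, use $L_\chi$ on the overlap, and use $L_2$ where $I_{j-1}\subset(u^{N+1})$. These lattices glue over $\{u^N\in I_j\}$. For $j=k$ and large $N$ this set is all of $\cpl X$.
\end{proof}

\begin{lem}\label{lem:residue}
Let $R$ be a Noetherian local ring over $S_0$, and let $P$ be a bundle over an $R$-algebra $\Lambda$. Suppose that $P$ is trivial over $\Lambda[t_1,\dots,t_N][1/g]$, where $g\in R[t_1,\dots,t_N]$ has a unit coefficient. Then $P$ is trivial.
\end{lem}
\begin{proof}
Substituting powers of one variable $t$, we may assume that $N=1$. If the residue field $k$ is infinite, we specialize $t$. Let $k$ be finite. The constant bundle $P$ over $\PP^1_\Lambda$ is trivial away from a finite subscheme $Z\subset\PP^1_R$ containing the section $t=0$. Let $A$ be the semilocal ring of $\PP^1_R$ at the closed points of $Z$.

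Choose a monic polynomial $\theta\in A[w]$ of large degree as follows. Along $t=0$ it is the product of $w$ and a polynomial irreducible over $k$. At the other closed points it is irreducible. Then $A'=A[w]/(\theta)$ is finite \'etale over $A$ and has an $R$-point. It has one rational closed point, and a bounded number of other closed points, all of large degree. Hence some $\tau\in A'$ embeds their first infinitesimal neighbourhoods in the closed fibre into $\Aff^1_k$. This $\tau$ is \'etale and embeds the preimage of $Z$ into $\Aff^1_R$. Apply Lemma~\ref{lem:hor} and restrict to the $R$-point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:arith}]
Choose $p$ such that $R$ is a $\Zp$-algebra. Since $R$ is normal, $G$ is the twist of a split group $G_0$ by a torsor under $G_0^{\rm ad}\rtimes\Pi$ with $\Pi$ finite. The given parabolic subgroup and a Levi subgroup reduce this torsor to a smooth subgroup $H_0$ with reductive identity component. Embed $H_0$ in some $\GL_n$ and put $S_0=\GL_n/H_0$. As $R$ is local, the $H_0$-torsor is pulled back from $S_0$. So we are in the setting of Section~\ref{sec:smooth}.

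Let $P$ be a generically trivial bundle over $R[1/u]$. Spread it out over $X^\circ$, where $X$ is as in Theorem~\ref{th:tower}, maps to $S_0$, and has $R$ as a local ring.

Suppose for the moment that $P$ extends to a bundle $L$ over a blow-up $Y_0\to X$ which is an isomorphism over $X^\circ$. The scheme $Y_0$ is a limit of finitely presented derived $X$-schemes with the same classical truncation, and $L$ is defined over one of them. Replace $Y_0$ by it, keeping the section $\sigma$ over $X^\circ$. Put $Y_1=L\times^G\overline G$. A generic trivialization of $P$ lifts $\sigma$ to $Y_1$ at the generic point. Theorem~\ref{th:tower} gives $W_1\to W_0\to X$, and we may take $W_0$ simple.

The map $W_1\to Y_1$ shows that, over $W_1$, the bundle $L$ is pulled back from the smooth stack $[G\backslash\overline G]$. The tautological bundle is trivial on the dense open substack $[G\backslash G]$. By $(*)$, $L$ has a smooth model over $W_1$, with $n=0$. By Theorem~\ref{th:descent}, $L$ is liftable over $W_0$.

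Apply $(*)$ to the boundary $W_0\to\Theta^n$ and take products with the models of $L$. This shows that $P=L|_{W_0^\circ}$ is liftable over $W_0$ with respect to its boundary. By Theorem~\ref{th:descent} again, $P$ is liftable over $X$. In particular, it has a smooth model over the localization $R'$ of some $R[t_1,\dots,t_N]$, $N\ge1$, at the extension of the maximal ideal. The ring $R'$ is local with infinite residue field, hence large. So $P$ is trivial over $R'[1/u]$ by Theorem~\ref{th:smooth}, and over $R[1/u]$ by Lemma~\ref{lem:residue}.

For $r=0$ our supposition holds with $Y_0=X$, so this case is proved. For arbitrary $r$, apply the case $r=0$ to the local rings of $X^\circ$. It shows that $P$ is Zariski locally trivial. Then Lemma~\ref{lem:lattice} provides $Y_0$ and $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By~\cite{Po}, every regular local ring $R$ is a filtered colimit of regular local rings $R_\alpha$ essentially of finite type over $\ZZ$. After localizing, the maps $R_\alpha\to R$ are local. Choose $\alpha$ such that the following data are defined over $R_\alpha$: the elements $u_i$, the group with its parabolic subgroup, the bundle, and a trivialization of the bundle over $R[1/uf]$ for some $f\ne0$. The $u_i$ are linearly independent in the cotangent space of $R$, hence also in that of $R_\alpha$. So Theorem~\ref{th:arith} applies to $R_\alpha$, and the bundle is trivial.
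\end{proof}

\end{document}
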